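\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}_2}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cb}{\partial^*}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Simply degenerate surface groups]{Simply degenerate surface groups\\ in Gromov hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonahon proved that a geometrically infinite end of a Kleinian surface group is simply degenerate. Barnard obtained a weak form of this for closed 3--manifolds with hyperbolic fundamental group.

We show that geometrically infinite implies simply degenerate, up to index two, for a closed surface group acting on any Gromov hyperbolic graph which has an equivariant Lipschitz map to a coarse $PD(3)$ space on which the group acts freely. No manifold and no cocompact action is required. In particular, a surface subgroup of a hyperbolic group $G$ which injects under a homomorphism from $G$ to a $PD(3)$ group is either quasiconvex or a virtual fiber of a 3--manifold subgroup of $G$. We also prove Barnard's conjecture that a simply geometrically infinite surface subgroup of an arbitrary hyperbolic group is simply degenerate.
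\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a hyperbolic 3--manifold without cusps which is homotopy equivalent to a closed surface $S$. Bonahon~\cite{Bo1} proved that if closed geodesics reach arbitrarily far into one of its ends, then the geodesic representatives of a sequence of \emph{simple} curves on $S$ exit that end. Barnard~\cite{Ba1} studied how much of this survives when constant curvature is replaced by Gromov hyperbolicity. For a geometrically infinite surface in a closed irreducible 3--manifold with hyperbolic fundamental group, he found simple curves whose representatives are not confined to a compact set. His argument does not show that they exit. He conjectured that this last step can be carried out in every torsion-free hyperbolic group.

For closed 3--manifolds these statements now follow from geometrization and Bonahon's theorem, and the covering theorem~\cite{Ca} shows that the surface is a virtual fiber. The proof of Cannon's conjecture announced in~\cite{OA} extends this to hyperbolic groups with 2--sphere boundary. Both routes pass through a cocompact action on $\Hyp^3$.

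In this paper we prove simple degeneracy where no such action is available. We separate the two roles that the 3--manifold plays in Bonahon's proof. One space $X$ supplies hyperbolicity, and a second space $Y$ supplies 3--dimensional Poincar\'e duality. They need only be related by an equivariant Lipschitz map $X\to Y$. The space $X$ can have any dimension, $Y$ need not be hyperbolic or a manifold, and neither need admit a cocompact action. We use neither geometrization nor~\cite{OA}.

Two comments will place this among earlier results. First, some 3--dimensional hypothesis is needed. Minsky and Wang~\cite{MW} study ending currents of general actions on hyperbolic spaces, and show that already in $\Hyp^4$ these need not be laminations. Lemma~\ref{lem:lam} shows that under our hypothesis limits of distorted geodesics are sums of two measured laminations.

Second, Barnard later showed that a surface group acting on a hyperbolic space with positive injectivity radius has a generating set that moves \emph{some} point a bounded distance~\cite{Ba2}. Bowditch extended and applied this result~\cite{Bw2,Bw3}. Theorem~\ref{thm:diam} is a statement of the same kind, with a different proof. What we need in addition is that the point can be prescribed on the axis of a simple curve of arbitrary length.

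\subsection{Definitions and Notation}\label{basic}

Let $S$ be a closed orientable hyperbolic surface of genus $g$, and let $H=\pi_1(S)$ act on $\Hyp^2$. A nontrivial element is \emph{simple} if it is freely homotopic to a simple closed curve.

Let $X$ be a connected graph with unit edges, not necessarily locally finite, on which $H$ acts. Fix a vertex $x_0$. Write $(p|q)_y=\frac12(d(y,p)+d(y,q)-d(p,q))$. We assume that $X$ is \emph{hyperbolic}: for some integer $\delta\geq1$ and all points $p,q,v,y$,
\begin{equation}\label{eq:hyp}
(p|q)_y\geq\min\{(p|v)_y,(v|q)_y\}-\delta.
\end{equation}
Then $(p|q)_y\leq d(y,[p,q])\leq(p|q)_y+2\delta$ for every geodesic $[p,q]$. We use stability of quasi-geodesics, the local-to-global principle and the linear isoperimetric inequality as in~\cite[III.H]{BH}.

The action is \emph{acylindrical} if for every $\epsilon$ there are $L_0,n_0$ such that, given two points at distance at least $L_0$, at most $n_0$ elements move both by at most $\epsilon$. Every element is then elliptic or loxodromic, and the stable translation lengths of loxodromics are bounded below in terms of $\delta$ and the acylindricity constants~\cite[Lemma 2.2]{Bw1}. Suppose that for each $r$ the number of elements moving a point by at most $r$ is bounded independently of the point. Then the action is acylindrical and all nontrivial elements are loxodromic. This holds when $X$ is a Cayley graph of a hyperbolic group containing $H$, and also under the hypotheses of Theorem~\ref{thm:main}.

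An \emph{axis} $h^*$ of a loxodromic $h$ is the union of the $\langle h\rangle$--translates of a geodesic $[x,hx]$, where the vertex $x$ minimizes $d(x,hx)$. For free actions, axes are the lifts of the minimal edge-loops of~\cite{Ba1}. In an acylindrical action axes are uniform quasi-geodesics. Indeed, if $d(x,hx)$ is large we use the local-to-global principle, and otherwise the lower bound on stable length. In particular two axes of $h$ are uniformly close.

We call $H$ \emph{geometrically infinite} if no bounded neighborhood of $Hx_0$ contains all axes, and \emph{simply geometrically infinite} if none contains the axes of all simple elements. We call $H$ \emph{simply degenerate} if there are simple $\sigma_i$ with $d(\sigma_i^*,Hx_0)\to\infty$. When $X/H$ is locally finite, a subsequence of the corresponding loops then exits an end.

All chains and cochains have coefficients in $\F$, and $\cb$ is the coboundary. Let $Y$ be a connected graph of bounded valence whose chain complex $C_1(Y)\to C_0(Y)$ has been extended to a chain complex $(C_i(Y))_{i\geq0}$ with distinguished bases. The basis elements are called \emph{cells}. Each cell is located at a vertex, with vertices located at themselves, and for each $i$ there is a bound on the number of $i$--cells at a vertex. Let $C_c^*(Y)$ denote the finitely supported cochains. A linear map between chains or cochains is \emph{local} if in each degree it moves supports a bounded distance. We call $Y$ a \emph{coarse $PD(3)$ space} if:
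\begin{enumerate}
\item[(Y1)] $\partial$ is local, and for all $i,r$ there is $R$ such that every reduced $i$--cycle supported in an $r$--ball bounds in the concentric $R$--ball;
\item[(Y2)] there are local chain maps $c\mapsto c^\sharp$ from $C_*(Y)$ to $C_c^{3-*}(Y)$, and $\xi\mapsto\xi^\flat$ in the other direction, whose compositions are homotopic to the identity by local chain homotopies.
\end{enumerate}
This is an algebraic, mod $2$ form of the definition of Kapovich and Kleiner~\cite{KK}. An action on $Y$ must preserve cells, locations and $\partial$, but need not preserve $\sharp$ or $\flat$. It is \emph{free} if it is free on vertices.

Uniformly acyclic triangulated 3--manifolds of bounded geometry are examples~\cite{KK}. So is a Cayley graph of any $PD(3)$ group $\Gamma$ over $\F$, a class containing all integral $PD(3)$ groups, orientable or not. To see this, extend the chain complex of the graph to a resolution by finitely generated free $\F\Gamma$--modules. Duality gives an equivariant homotopy equivalence with $C_c^{3-*}$, and equivariant maps between such modules are local.

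If $H$ acts freely on a coarse $PD(3)$ space, the complement of a large neighborhood of an orbit has exactly two components reaching arbitrarily far from the orbit (Lemma~\ref{lem:sides}). Let $H_0$ be the subgroup of index at most two that preserves each of them, and put $S_0=\Hyp^2/H_0$. Thus $H_0=H$ exactly when $Y/H$ has two ends.

Here is the main theorem.

\begin{thm}\label{thm:main}
Let $H$ act on a hyperbolic graph $X$, and act freely on a coarse $PD(3)$ space $Y$. Suppose there is an equivariant Lipschitz map $\Phi$ from the vertices of $X$ to the vertices of $Y$. Then the following are equivalent for the action on $X$:
\begin{enumerate}
\item the orbit map of $H$ is not a quasi-isometric embedding;
\item $H$ is geometrically infinite;
\item $H_0$ is simply geometrically infinite;
\item $H_0$ is simply degenerate.
\end{enumerate}
\end{thm}

In the setting of~\cite{Ba1} the 3--manifold is aspherical and the cover corresponding to $H$ has two ends. The main theorem of that paper is therefore the equivalence of (2) and (3) when $X=Y$ is a Cayley graph of the 3--manifold group. The step from (3) to (4) needs no duality.

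\begin{thm}\label{thm:diam}
Let $H$ act acylindrically on a hyperbolic graph $X$. There is $D$, depending only on $g$, $\delta$ and the acylindricity constants, such that for every loxodromic simple $\sigma$ and every vertex $x\in\sigma^*$:
\begin{enumerate}
\item $\sigma^*$ lies in the $D$--neighborhood of $Hx$;
\item $H$ is generated by the elements $h$ with $d(x,hx)\leq D$.
\end{enumerate}
\end{thm}

For a subgroup of a hyperbolic group we apply the definitions to a Cayley graph. The first part of the next theorem contains Barnard's conjecture.

\begin{thm}\label{thm:groups}
Let $H$ be a subgroup of a hyperbolic group $G$.
\begin{enumerate}
\item $H$ is simply geometrically infinite if and only if it is simply degenerate, if and only if some $t\in G$ normalizes $H$ and induces a pseudo-Anosov mapping class of $S$.
\item Suppose a homomorphism $\psi\colon G\to\Gamma$ to a $PD(3)$ group over $\F$ is injective on $H$. Then either $H$ is quasiconvex in $G$, or some $t\in G$ normalizes $H_0$ and induces a pseudo-Anosov class of $S_0$. In the second case $\psi$ maps $\langle H_0,t\rangle$ isomorphically onto a finite-index subgroup of $\Gamma$.
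\end{enumerate}
\end{thm}

In particular, if $\Gamma$ is not hyperbolic then $H$ is quasiconvex in $G$, however distorted it may be in $\Gamma$.

\begin{rem}
Theorem~\ref{thm:main} fails without $Y$, even for Cayley graphs, and $H_0$ cannot be replaced by $H$; see Section~\ref{examples}. On the other hand, our hypotheses bound translation lengths from below. We therefore do not recover Bonahon's theorem for Kleinian groups with arbitrarily short geodesics. As in~\cite{Ba1}, our statements concern the group and not an individual end.
\end{rem}

\subsection{Structure of the paper}

Section~\ref{intnum} proves an intersection number estimate for geodesic segments in $\Hyp^2$ whose endpoints are close in $X$. The idea comes from Bonahon's intersection lemma~\cite[Prop.~3.4]{Bo1}. The new difficulties are that $Y$ is not a manifold, and that a geodesic of $X$ may pass from one side of the surface to the other in $Y$. Section~\ref{currents} uses the estimate to produce laminations. Section~\ref{ladders} introduces ladders, which take the place of both the train track straightening and the pleated surfaces of~\cite{Bo1}, and proves Theorem~\ref{thm:diam}. Section~\ref{proof} completes the proofs and gives the examples.

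\section{Intersection Number}\label{intnum}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:main}. The letter $C$ denotes a constant depending only on the actions and on the choices fixed below; it may change from line to line. We write $|c|$ for the number of cells in the support of a chain or cochain $c$.

\subsection{The two sides of an orbit}

Let $P$ be $\Hyp^2$ with the lift of a geodesic triangulation of $S$. Let $o$ be a vertex of $P$, and let $[P]$ be the sum of all triangles. Recall that $H^0_c(P)=H^1_c(P)=0$, and that evaluation on $[P]$ identifies $H^2_c(P)$ with $\F$.

Extend $\Phi$ equivariantly, sending edges to edge-paths of bounded length. Choose an equivariant map $\iota\colon P^{(1)}\to X$ sending edges to edge-paths, with $\iota(o)=x_0$. Both $C_*(P)$ and $C_*(Y)$ are free resolutions of $\F$ over $\F H$. Hence $\Phi\iota$ extends to an equivariant chain map $f\colon C_*(P)\to C_*(Y)$, which has an equivariant homotopy inverse $\rho$. Choose an equivariant $J$ with $1+f\rho=\partial J+J\partial$.

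The \emph{depth} of a cell is its distance from the orbit of $y_0=f(o)$. In each dimension there are finitely many orbits of cells of depth at most $r$. Equivariant maps out of $C_*(P)$ extend to infinite chains, and they pull finitely supported cochains back to finitely supported cochains.

For a vertex $y$ choose a 1--chain $p$ with $\partial p=y+y_0$, and set
\[
\chi(y)=\pr{p^\sharp}{f[P]}\in\F.
\]
This does not depend on $p$, since 1--cycles are boundaries and $f[P]$ is a cycle. Choose $r_0$ so that $\chi$ is constant along paths of depth greater than $r_0$, and so that the vertices of depth at most $r_0$ span a connected subgraph containing $f(P^{(0)})$. Let $Y_r^+$ and $Y_r^-$ be the sets of vertices of depth greater than $r$ on which $\chi=1$ and $\chi=0$, respectively.

The next two lemmas are instances of coarse Alexander duality~\cite{KK}. We prove them in the form we need.

\begin{lem}\label{lem:sides}
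The sets $Y_r^\pm$ are nonempty for all $r$. For each $r$ there is $R$ such that, for $i\leq2$, every reduced $i$--cycle supported in $Y_R^\pm$ bounds a chain supported in $Y_r^\pm$. For large $r$, each element of $H$ preserves or exchanges $Y_r^+$ and $Y_r^-$.
\end{lem}

\begin{proof}
Call a chain or cochain \emph{deep} if the depth of its support is bounded below by a function of $R$ tending to infinity. Local maps preserve this property.

Let $\zeta$ be the indicator cochain of a triangle of $P$, and let $\xi$ be the restriction of the cocycle $\rho^*\zeta$ to the cells of depth at most $R$. Then $\xi$ has finite support and $\cb\xi$ is deep. For large $R$ we have $\pr{\xi}{f[P]}=\pr{\zeta}{\rho f[P]}=1$. The 1--chain $p=\xi^\flat$ has deep boundary. By (Y2), $p^\sharp+\xi$ is a finitely supported coboundary plus a deep cochain. Thus
\[
\sum_{y\in\partial p}\chi(y)=\pr{p^\sharp}{f[P]}=1.
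\]
Since $\partial p$ has an even number of vertices, $\chi$ takes both values on it. This proves the first claim.

Now let $z$ be a reduced $i$--cycle in $Y_R^\pm$. Write $z=\partial E$ and $\xi=E^\sharp$. Since $\cb\xi=z^\sharp$ is deep, $f^*\xi$ is a cocycle of degree $2-i$ when $R$ is large. It equals $\cb\zeta$ for a finitely supported $\zeta$. This is automatic for $i=1,2$, and for $i=0$ it holds because $\pr{\xi}{f[P]}=\sum_{y\in z}\chi(y)=0$. Therefore
\[
\xi=\cb(\rho^*\zeta+J^*\xi)+J^*z^\sharp.
\]
The last term is deep, because $J$ carries cells of bounded depth to chains of bounded depth. Let $\eta$ be the restriction of $\rho^*\zeta+J^*\xi$ to the cells of depth at most $R$. It has finite support, $\xi'=\xi+\cb\eta$ is deep, and $\cb\xi'=z^\sharp$. Applying $\flat$ and (Y2), we find that $z$ bounds a deep chain. A deep cell lies on the same side as the cells of its boundary, so we may discard the part of this chain on the wrong side. This proves the second claim.

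By the case $i=0$, two sufficiently deep vertices are on the same side if and only if they are joined by a path of depth greater than $r_0$. This relation is $H$--invariant, which gives the last claim.
\end{proof}

\begin{lem}\label{lem:null}
For each $r$ there is $R$ with the following property. If $\xi\in C_c^2(Y)$ and $\cb\xi$ is supported in depth at most $r$, then $\pr{\xi}{\Sigma}=0$ for every possibly infinite 2--cycle $\Sigma$ supported in depth greater than $R$.
\end{lem}

\begin{proof}
The boundary of $\xi^\flat$ has depth at most $r+C$. Hence it bounds a 1--chain $p$ of depth at most $r+r_0+C$, and $\xi^\flat+p=\partial E$ for some $E$. If $\mathsf h$ is the cochain homotopy in (Y2), then
\[
\xi=\cb(E^\sharp+\mathsf h\xi)+p^\sharp+\mathsf h\cb\xi.
\]
The first term vanishes on cycles. The other two have depth bounded in terms of $r$.
\end{proof}

From now on ``equivariant'' refers to $H_0$. Fix an equivariant Alexander--Whitney diagonal $\D_P$ on $P$. Fix also an equivariant augmentation-preserving chain map $\D_Y\colon C_*(Y)\to C_*(Y)\otimes C_*(Y)$ which is local in both factors. It is constructed on orbit representatives by induction on dimension, using (Y1) and the K\"unneth formula. These diagonals define cup products, $\omega\cup\omega'=(\omega\otimes\omega')\circ\D$, which satisfy the Leibniz rule.

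We next push the plane off to either side.

\begin{lem}\label{lem:push}
For all sufficiently large $r$ there are equivariant maps as follows:
\begin{enumerate}
\item augmentation-preserving chain maps $F^\pm\colon C_*(P)\to C_*(Y)$ with images supported in $Y_r^\pm$;
\item chain homotopies $Q^\pm$ from $(F^\pm\otimes F^\pm)\D_P$ to $\D_YF^\pm$, with images supported in $Y_r^\pm$ in both factors;
\item a chain homotopy $K$ from $F^+$ to $F^-$ with $\pr{y^\sharp}{K[P]}=1$ for all $y\in f(P^{(0)})$.
\end{enumerate}
\end{lem}

\begin{proof}
Using Lemma~\ref{lem:sides}, define $F^\pm$ on orbit representatives of vertices, edges and triangles in turn. By starting deep enough we can make the images as deep as we wish.

Let $A_R$ be the subcomplex spanned by the cells of dimension at most $3$ in $Y_R^\pm$ and their boundaries. By Lemma~\ref{lem:sides}, for each $r'$ the inclusion $A_R\to A_{r'}$ is zero on reduced homology in degrees at most $2$ once $R$ is large. By the K\"unneth formula the same holds for $A_R\otimes A_R\to A_{r'}\otimes A_{r'}$. So if $F^\pm$ is deep enough, $Q^\pm$ can be defined on vertices, edges and triangles in turn.

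Choose equivariant homotopies $K^\pm$ from $f$ to $F^\pm$, and put $K=K^++K^-$. Take a vertex $y^-$ on the negative side, so deep that $(y^-)^\sharp$ misses $K^+[P]$. Join it to $y$ by a path $p$ that descends monotonically to depth $r_0$ and then stays at depth at most $r_0$. This path avoids $Y_{r_0}^+$, so for large $r$ the cochain $p^\sharp$ misses $F^+[P]$. Hence
\[
\pr{y^\sharp}{K^+[P]}=\pr{(\partial p)^\sharp}{K^+[P]}=\pr{p^\sharp}{f[P]+F^+[P]}=\chi(y)+\chi(y^-).
\]
In the same way $\pr{y^\sharp}{K^-[P]}=\chi(y)+\chi(y^+)$ for a deep vertex $y^+$ on the positive side. The sum is $1$.
\end{proof}

Choose $r_1$ so that, for every 1--chain $c$ of $P$, the translates of $(fc)^\sharp$ and their cup products with 1--cochains, in either order, are supported in depth at most $r_1$. This depends only on $f$, $\sharp$ and $\D_Y$. Now fix $F^\pm$, $Q^\pm$ and $K$, taking $r$ larger than both $r_1$ and the number $R$ that Lemma~\ref{lem:null} assigns to $r_1$.

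\subsection{The intersection estimate}

Angles between geodesics are taken in $(0,\pi/2]$.

\begin{prop}\label{prop:int}
There are constants $C$ and $C_\eta$, for $\eta>0$, with the following property. Let $1\neq h_0\in H_0$, let $a\colon[0,\ell]\to\Hyp^2$ be the geodesic from $o$ to $h_0o$, and let $k=d(x_0,h_0x_0)$. Then $[0,\ell]$ has a partition into sets $I^+$ and $I^-$, each a union of at most $Ck$ intervals, such that for either sign and every $\eta$,
\[
\#\{h\in H_0\mid a(I^\pm)\text{ crosses }h\,a(I^\pm)\text{ at an angle}\geq\eta\}\leq C_\eta k\ell.
\]
\end{prop}

\begin{proof}
We have $1\leq k\leq C\ell$. We will repeatedly use the following count, which holds because the actions are free and the valences are bounded. If $A$ and $B$ are finite sets of cells of given dimensions, both in $P$ or both in $Y$, then
\begin{equation}\label{eq:count}
\#\{h\mid d(A,hB)\leq c\}\leq C(c)\,|A|\,|B|.
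\end{equation}

\emph{Step 1: the partition.} Let $\bar a$ be an edge-path in $P$ from $o$ to $h_0o$ of length at most $C\ell$. Let $\beta$ be the image under $\Phi$ of a geodesic $[x_0,h_0x_0]$. By the linear isoperimetric inequality in $X$, the loop formed by $\iota\bar a$ and this geodesic is a sum of at most $C\ell$ loops of bounded length. Mapping these to $Y$ and filling them by (Y1) gives a 2--chain $E$ with $\partial E=f\bar a+\beta$ and $|E|\leq C\ell$. Put $\omega=E^\sharp$ and $\theta^\pm=(F^\pm)^*\omega$. Then
\[
\cb\omega=(f\bar a)^\sharp+\beta^\sharp,\qquad \cb\theta^\pm=(F^\pm)^*\beta^\sharp,\qquad |\omega|,|\theta^\pm|\leq C\ell,\qquad|\beta^\sharp|\leq Ck.
\]

Let $Z$ be the set of triangles of $P$ that contain $o$ or $h_0o$, or lie in the support of $\cb\theta^+$ or $\cb\theta^-$, or have an edge in the support of $K^*\beta^\sharp$. Then $|Z|\leq Ck$.

Let $\pi\colon\Hyp^2\to\R$ be nearest point projection to the line extending $a$, parametrized so that $\pi(a(s))=s$. Let $\Omega_s$ be the sum of the triangles whose barycenters project into $(-\infty,s)$. Define
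\[
m^\pm(s)=\pr{\cb\theta^\pm}{\Omega_s},\qquad I^+=\{s\in[0,\ell]\mid m^+(s)=1\},\qquad I^-=[0,\ell]-I^+.
\]
The function $m^+$ changes value at most $|Z|$ times, so $I^\pm$ is a union of at most $Ck$ intervals.

Fix a large $R$, which will depend on $\eta$. Call $s\in[0,\ell]$ \emph{clear} if no triangle of $Z$ meets $\pi^{-1}[s-R,s+R]$. The parameters that are not clear are covered by $CRk$ unit intervals. By~\eqref{eq:count}, there are at most $CRk\ell$ elements $h$ for which $a$ and $ha$ cross at a point that is not clear on one of them. It remains to count crossings at clear points.

\emph{Step 2: $m^\pm=1$ at the clear points of $I^\pm$.} For clear $s$ we have
\[
m^+(s)+m^-(s)=\pr{\beta^\sharp}{\partial K\Omega_s+K\partial\Omega_s}
=\pr{f(o)^\sharp+f(h_0o)^\sharp}{K\Omega_s}+\pr{K^*\beta^\sharp}{\partial\Omega_s}.
\]
The last term vanishes, since $\partial\Omega_s$ lies within bounded distance of $\pi^{-1}(s)$. Only triangles within bounded distance of $o$ or $h_0o$ contribute to the other term. As $R<s<\ell-R$, all triangles of the first kind belong to $\Omega_s$ and none of the second kind do. So the sum equals $\pr{f(o)^\sharp}{K[P]}=1$, which proves the claim.

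From here on we fix a sign and drop it from the notation.

\emph{Step 3: $\pr{\theta\cup h\theta}{[P]}=0$ for all but $Ck\ell$ elements $h$.} Exclude those $h$ for which $\supp\omega$ comes within a large constant distance of $h\supp\beta^\sharp$, or $\supp\beta^\sharp$ comes within that distance of $h\supp\omega$. By~\eqref{eq:count} this excludes at most $Ck\ell$ elements. The homotopy $Q$ gives
\[
\pr{\theta\cup h\theta}{[P]}=\pr{\omega\cup h\omega}{F[P]}+\pr{\cb\omega\otimes h\omega+\omega\otimes h\cb\omega}{Q[P]}.
\]
Each term of $Q[P]$ is a tensor product of two cells at bounded distance from one another, both of depth greater than $r_1$. On such cells $\cb\omega=\beta^\sharp$ and $h\cb\omega=h\beta^\sharp$. Thus the last pairing vanishes for the remaining $h$. For these $h$ we also have
\[
\cb(\omega\cup h\omega)=(f\bar a)^\sharp\cup h\omega+\omega\cup h(f\bar a)^\sharp,
\]
which is supported in depth at most $r_1$. So $\pr{\omega\cup h\omega}{F[P]}=0$ by Lemma~\ref{lem:null}.

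\emph{Step 4: straightening $\theta$.} View $\theta$ as a 1--chain in the dual graph of $P$. It is an edge-disjoint union of cycles and of paths that join the triangles of $\supp\cb\theta$ in pairs. For each path, take the hyperbolic geodesic between the barycenters of its two end triangles, and call this a \emph{chord}. The cochain dual to a chord counts its crossings with the edges of $P$, after a small perturbation if necessary. Let $\hat\theta$ be the sum of these cochains.

Then $\cb\hat\theta=\cb\theta$ and $|\hat\theta|\leq C|\theta|\leq C\ell$. Since $H^1_c(P)=0$, we have $\theta+\hat\theta=\cb u$ for a finitely supported 0--cochain $u$. The linear isoperimetric inequality in $\Hyp^2$ gives $|u|\leq C|\cb u|\leq C\ell$. By the Leibniz rule,
\[
\pr{\hat\theta\cup h\hat\theta}{[P]}=\pr{\theta\cup h\theta}{[P]}+\pr{u\cup h\cb\theta}{[P]}+\pr{\cb\theta\cup hu}{[P]}.
\]
As $|\cb\theta|\leq Ck$, Step 3 and~\eqref{eq:count} show that the left side vanishes for all but $Ck\ell$ elements $h$.

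\emph{Step 5: a clear crossing gives $\pr{\hat\theta\cup h\hat\theta}{[P]}=1$.} Suppose $a$ and $ha$ cross at $a(s)=ha(s')$ at an angle at least $\eta$, with $s$ and $s'$ clear points of $I$. The endpoints of the chords lie in the half-planes
\[
A_1=\pi^{-1}(-\infty,s-R),\qquad A_2=\pi^{-1}(s+R,\infty).
\]
The endpoints of their $h$--translates lie in the corresponding half-planes $B_1,B_2$ for $ha$ and $s'$. Seen from the crossing point, these four half-planes shrink to the four ideal endpoints of the two lines as $R\to\infty$. Take $R$ large in terms of $\eta$. Then each $A_i$ is far from the convex hull of $B_1\cup B_2$, each $B_i$ is far from the convex hull of $A_1\cup A_2$, and every segment from $A_1$ to $A_2$ crosses every segment from $B_1$ to $B_2$ exactly once.

If the endpoints of each of two segments are far from the other segment, the cup product of their dual cochains evaluates on $[P]$ to their intersection number. A chord with both ends in one half-plane stays there and contributes nothing. The number of chords from $A_1$ to $A_2$ has parity $m(s)$, and the number of translated chords from $B_1$ to $B_2$ has parity $m(s')$. By Step 2,
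\[
\pr{\hat\theta\cup h\hat\theta}{[P]}=m(s)\,m(s')=1.
\]
By Step 4 there are at most $Ck\ell$ such $h$.
\end{proof}

\section{Geodesic Currents}\label{currents}

We use two standard facts~\cite{Bo2,FLP}. A finite measure on the unit tangent bundle $T^1S_0$ that is invariant under the geodesic flow and under reversal of direction is the same as a geodesic current. It is a measured lamination exactly when no two geodesics in its support cross. Also, weighted simple closed geodesics are dense among measured laminations. Hence every vector tangent to the support of a measured lamination is a limit of vectors tangent to simple closed geodesics.

Let $h_n\in H_0$, and define $a_n$, $\ell_n$, $k_n$ as in Proposition~\ref{prop:int}. Let $\mu_n$ be the probability measure on $T^1S_0$ obtained by pushing forward normalized length on $[0,\ell_n]$ by the tangent vector of $a_n$.

\begin{lem}\label{lem:lam}
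Suppose $\ell_n\to\infty$, $k_n/\ell_n\to0$ and $\mu_n\to\mu$ weakly. Then $\mu$, symmetrized under reversal of direction, is a sum of two measured laminations, one of which may be zero. In particular every vector in $\supp\mu$ is a limit of vectors tangent to simple closed geodesics of $S_0$.
\end{lem}

\begin{proof}
The partition $I_n^\pm$ gives a decomposition $\mu_n=\mu_n^++\mu_n^-$. Pass to a subsequence with $\mu_n^\pm\to\mu^\pm$. Since $I_n^\pm$ consists of $o(\ell_n)$ intervals, $\mu^\pm$ is flow invariant.

Suppose $\supp\mu^+$ contains two nonparallel vectors at the same point. They have neighborhoods $V$ and $V'$ with the following property, for some $\epsilon,\eta>0$. Whenever the tangent vectors of $a_n$ at $s$ and $s'$ project into $V$ and $V'$, some $H_0$--translate of $a_n[s'-\epsilon,s'+\epsilon]$ crosses $a_n[s-\epsilon,s+\epsilon]$ at an angle at least $\eta$.

Consider the pairs $(s,s')$ of this kind for which both parameter intervals lie in $I_n^+$. Because $\mu^+(V)$ and $\mu^+(V')$ are positive and $I_n^+$ has $o(\ell_n)$ components, these pairs form a set of area at least $c\ell_n^2$ for some $c>0$ and all large $n$. Two geodesics of $\Hyp^2$ cross at most once, so each $h\in H_0$ accounts for area at most $4\epsilon^2$. Proposition~\ref{prop:int} now gives $c\ell_n^2\leq4\epsilon^2C_\eta k_n\ell_n$, contradicting $k_n/\ell_n\to0$. The same argument applies to $\mu^-$.
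\end{proof}

\section{Ladders}\label{ladders}

This section does not involve $Y$. Triangles in $X$ have no area bound, which is the obstacle identified in~\cite{Ba1}. We replace area by a weight that decays exponentially with the distance from the center of a triangle. Put $w(r)=2^{-r/2\delta}$. The following is Frink's chain inequality, familiar from the construction of visual metrics.

\begin{lem}\label{lem:chain}
For any points $y,v_0,\dots,v_m$ of $X$ with $m\geq1$,
\[
w\big((v_0|v_m)_y\big)\leq2\sum_{i=1}^m w\big((v_{i-1}|v_i)_y\big).
\]
\end{lem}

\begin{proof}
Let $s$ be the sum. Choose $j$ so that the terms before the $j$th add up to at most $s/2$, and so do the terms after it. By induction, $w$ is at most $s$ on each of $(v_0|v_{j-1})_y$, $(v_{j-1}|v_j)_y$ and $(v_j|v_m)_y$; the first is omitted if $j=1$ and the last if $j=m$. Two applications of~\eqref{eq:hyp} cost a factor $w(-2\delta)=2$.
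\end{proof}

\subsection{The construction}

Let $\T$ be a triangulated surface, possibly with boundary, with a map from its vertices to the vertices of $X$. We use the same letter for a vertex and its image. For each oriented edge $(p,q)$ choose a geodesic $[p,q]$ in $X$. For a triangle with ordered vertices $\Delta=(p,q,v)$ and for $r\geq0$, let $z(\Delta,r)$ be the point of $[q,p]$ at distance $\max\{0,(p|v)_q-r\}$ from $q$. We call $z(\Delta,0)$ a \emph{center}.

Fix $L\geq3\delta$. Let $(p_0,q_0)$ be an edge of a triangle $\Delta_1$, and let $y$ be a vertex of $[p_0,q_0]$ at distance at least $L$ from both ends. The \emph{ladder} of $y$ consists of triangles $\Delta_i$ and edges $(p_i,q_i)$, called \emph{rungs}, defined as follows. Let $v$ be the vertex of $\Delta_i$ opposite the rung $(p_{i-1},q_{i-1})$, and put
\[
r_i=\max\{(v|p_{i-1})_y,\ (v|q_{i-1})_y\}\in\tfrac12\Z.
\]
Obtain $(p_i,q_i)$ from $(p_{i-1},q_{i-1})$ by replacing with $v$ an endpoint that realizes the maximum. Order the vertices of $\Delta_i$ as (replaced, retained, new). Let $\Delta_{i+1}$ be the other triangle containing $(p_i,q_i)$. We stop instead if there is no such triangle, or if it has already been visited.

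Say the ladder is \emph{straight through $m$} if $\sum_{i\leq m}w(r_i)\leq w(L)/2$. Every ladder is straight through $0$.

\begin{lem}\label{lem:ladder}
Suppose the ladder is straight through $m$. Then:
\begin{enumerate}
\item $(p_0|p_m)_y\geq L$, $(q_0|q_m)_y\geq L$, and $y$ is within $4\delta$ of every geodesic from $p_m$ to $q_m$;
\item if $\Delta_{m+1}$ is defined, then $d(y,z(\Delta_{m+1},r_{m+1}))\leq13\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
If $p_0$ has not been replaced, then $(p_0|p_m)_y=d(y,p_0)\geq L$. Otherwise apply Lemma~\ref{lem:chain} to the successive values of $p_i$. The same goes for $q_m$. Since $(p_0|q_0)_y=0$ and $L>2\delta$, two applications of~\eqref{eq:hyp} give $(p_m|q_m)_y\leq2\delta$. This proves (1).

Write $\Delta_{m+1}=(p,q,v)$ and $r=r_{m+1}=(p|v)_y$. We have $(p|q)_y\leq2\delta$ and $(q|v)_y\leq r$, so $(q|v)_y\leq3\delta$ by~\eqref{eq:hyp}. The identity
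\[
d(y,q)=(p|v)_q-r+(q|v)_y+(p|q)_y
\]
shows that $d(y,q)$ is within $5\delta$ of $(p|v)_q-r$. A point of $[q,p]$ within $4\delta$ of $y$ is therefore within $9\delta$ of $z(\Delta_{m+1},r)$.
\end{proof}

The first application is a form of a lemma of Ol'shanskii on polygons~\cite{Ol}. Consider a geodesic polygon whose corners are vertices of $X$. Call a vertex of $X$ on one of its sides \emph{isolated} if it is more than $26\delta$ from every other side.

\begin{lem}\label{lem:polygon}
A geodesic $n$--gon, $n\geq3$, has at most $Cn$ isolated vertices, where $C$ depends only on $\delta$.
\end{lem}

\begin{proof}
Triangulate an abstract $n$--gon by diagonals and take $L=3\delta$. The ladder of an isolated vertex $y$ ends on another side, so by Lemma~\ref{lem:ladder}(1) it fails to be straight through its last step. Let $m$ be the first index at which it fails. Then $\sum_{i\leq m}w(r_i)>w(L)/2$, and $y$ is within $13\delta$ of $z(\Delta_i,r_i)$ for every $i\leq m$.

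The isolated vertices within $13\delta$ of a given point all lie on one side, so there are at most $26\delta+1$ of them. There are fewer than $6n$ ordered triangles. Summing over $y$, the number of isolated vertices times $w(L)/2$ is at most $6n(26\delta+1)\sum_{j\geq0}w(j/2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diam}}

Axes are uniform quasi-geodesics. So there is $M$ such that, if $p$ lies between $q$ and $q'$ on an axis, then $d(p,[q,q'])\leq M$. Let $L_0,n_0$ be the acylindricity constants for $\epsilon=100\delta$, and put $L=\max\{L_0,M+3\delta\}$. Choose $R\geq L$ with
\begin{equation}\label{eq:R}
12(4g-2)\,n_0\sum_{r\in\frac12\Z,\ r>R}w(r)\leq w(L)/2.
\end{equation}

We start as in the construction of simplicial hyperbolic surfaces~\cite{Bo1}. Take a one-vertex triangulation of $S$ having $\sigma$ as an edge; it has $4g-2$ triangles. Let $\T$ be its lift to the universal cover, which is simplicial because the vertex has degree greater than $6$. Choose a vertex $p$ such that $(p,\sigma p)$ is a lift of that edge, and map $hp$ to $hx$. Choose the geodesics for oriented edges equivariantly, with $[p,\sigma p]\subset\sigma^*$. Then every vertex of $\T$ lies on a properly embedded line of edges whose vertices map, in order, to a translate of $\sigma^*$.

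Let $\Theta$ be the union of the chosen geodesics. It is connected and $H$--invariant, and it contains $\sigma^*$. Let $Z$ consist of $Hx$ and all centers, so that $Z$ is a union of at most $24g$ orbits. We claim that every vertex $y$ of $\Theta$ is within $R+13\delta$ of $Z$.

Suppose not, and consider a ladder of $y$. Call step $i$ \emph{regular} if the ladder is straight through $i-1$. At a regular step Lemma~\ref{lem:ladder}(2) puts $y$ within $13\delta+r_i$ of a center, so $r_i>R$. The \emph{type} of a step records the $H$--orbit of the ordered triangle $\Delta_i$, whether $p_{i-1}$ or $q_{i-1}$ is retained, and the number $r_i$. There are $12(4g-2)$ types for each value of $r_i$.

We show that at most $n_0$ regular steps have a given type. Say $q$ is retained in this type, and let $y'$ be the point of $[p_0,q_0]$ at distance $L$ from $y$ towards $q_0$. Let $i$ and $j$ be two regular steps of this type, with $\Delta_j=h\Delta_i$. By Lemma~\ref{lem:ladder}(2), $d(y,hy)\leq26\delta$. By Lemma~\ref{lem:ladder}(1), both $(y'|q_{i-1})_y$ and $(y'|q_{j-1})_y$ are at least $L-\delta$. Since $hq_{i-1}=q_{j-1}$, we get $(hy'|q_{j-1})_y\geq L-27\delta$, and hence $(hy'|y')_y\geq L-28\delta$. Therefore
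\[
d(y',hy')\leq L+(L+26\delta)-2(L-28\delta)=82\delta.
\]
So $h$ moves both $y$ and $y'$ by at most $100\delta$. For fixed $i$, distinct $j$ give distinct $h$, and acylindricity gives the bound $n_0$.

By~\eqref{eq:R}, the regular steps have total weight at most $w(L)/2$. By induction every step is regular, and the ladder is straight throughout. Moreover $r_i\leq d(y,p_{i-1})\leq4\delta+d(p_{i-1},q_{i-1})$ is bounded, since there are finitely many orbits of edges. So only finitely many types occur, and the ladder stops on reaching a triangle already visited.

No vertex is both a $p_i$ and a $q_j$, since that would give $(p_0|q_0)_y\geq L-\delta$. Hence the two rungs of $\Delta_i$ are its only edges joining a $p$--vertex to a $q$--vertex. It follows that the last rung is $(p_0,q_0)$, and that the arcs joining midpoints of consecutive rungs form a simple closed curve in the plane $\T$. This curve meets no edges other than rungs, and it separates the $p_i$ from the $q_j$. By symmetry we may assume that the $p_i$ are inside.

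The line through $p_0$ that covers $\sigma$ leaves the inside in both directions. It therefore contains vertices $q_i$ and $q_j$ with $p_0$ between them. Choose $z\in[q_i,q_j]$ with $d(z,p_0)\leq M$. By the triangle inequality and Lemma~\ref{lem:ladder}(1),
\[
(z|q_i)_y\geq(q_j|q_i)_y\geq L-\delta.
\]
Thus $(p_0|q_i)_y\geq L-\delta-M\geq2\delta$. As $(q_i|q_0)_y\geq L$, inequality~\eqref{eq:hyp} gives $(p_0|q_0)_y\geq\delta$. This contradicts $y\in[p_0,q_0]$ and proves the claim.

The image of $\Theta$ in $X/H$ is connected and is covered by $24g$ balls of radius $R+13\delta+1$. So $\Theta$ lies within $D_0=48g(R+13\delta+1)$ of $Hx$, which gives (1). Given $h\in H$, follow an edge-path in $\Theta$ from $x$ to $hx$. For each of its vertices choose an orbit point $h_ix$ within $D_0$, starting with $h_0=1$ and ending with $h$. Each $h_{i-1}^{-1}h_i$ moves $x$ by at most $D=2D_0+1$, which gives (2). \qed

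\section{Proof of Theorem~\ref{thm:main}}\label{proof}

Choose a bounded set containing $o$ that meets each $H_0$--orbit in $\Hyp^2$ exactly once. Define $\tau\colon\Hyp^2\to X$ by sending the $h$--translate of this set to $hx_0$. Then $d(\tau u,\tau v)\leq Cd(u,v)+C$. Since the action on $X$ is proper, a bound on $d(\tau u,\tau v)$ gives a bound on $d(u,v)$.

\begin{lem}\label{lem:stable}
If $H_0$ is not simply geometrically infinite, there is $\lambda\geq1$ such that $d(\tau u,\tau v)\geq d(u,v)/\lambda-\lambda$ whenever $u$ and $v$ lie on one lift of a simple closed geodesic of $S_0$.
\end{lem}

\begin{proof}
Let $\sigma\in H_0$ be simple, and let $(v_j)_{j\in\Z}$ be the vertices of $\sigma^*$ in order. Choose $g_j\in H_0$, equivariantly under $\sigma$, with $d(v_j,g_jx_0)$ uniformly bounded. By properness $d(g_jo,g_{j+1}o)$ is uniformly bounded. Since $\sigma^*$ is a uniform quasi-geodesic and $\tau$ is coarsely Lipschitz, both $d(g_ix_0,g_jx_0)$ and $d(g_io,g_jo)$ are comparable to $|i-j|$, with uniform multiplicative and additive constants. Thus $(g_jo)$ is a $\sigma$--invariant uniform quasi-geodesic in $\Hyp^2$. It lies at uniformly bounded Hausdorff distance from the geodesic axis of $\sigma$, and the inequality follows.
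\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:diam}(1), applied to $H_0$, shows that (3) implies (4). Clearly (4) implies (2). If the orbit map is a quasi-isometric embedding, then $\tau$ takes the axis of any $h$ in $\Hyp^2$ to a uniform quasi-geodesic, which is uniformly close to $h^*$. So (2) implies (1).

Assume (1), and suppose that (3) fails. There are $h_n\in H_0$ with $\ell_n\to\infty$ and $k_n/\ell_n\to0$, and we may assume that $\mu_n\to\mu$. Let $T$ be a large number, to be chosen below. No other constant in this proof will depend on $T$ or $n$.

By Lemma~\ref{lem:lam}, $\supp\mu$ has a closed neighborhood $U$ such that every geodesic segment of length $T$ with initial vector over $U$ stays within distance $1$ of a lift of a simple closed geodesic. Call these segments \emph{good}. By Lemma~\ref{lem:stable}, $\tau$ maps good segments to uniform quasi-geodesics.

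Move along $a_n$, cutting off a good segment whenever possible. Since $\mu_n(U)\to1$, what remains has length $o(\ell_n)$. Divide each remaining interval into as few pieces of length at most $1$ as possible. For large $n$ this cuts $a_n$ into at most $3\ell_n/T$ pieces, of which at least $\ell_n/2T$ are good.

For each piece, join the $\tau$--images of its endpoints by a geodesic in $X$. This side is within Hausdorff distance $C$ of the image of the piece. Together with a \emph{closing side} $[x_0,h_nx_0]$, these geodesics form a polygon. For large $T$ each good side has length at least $T/2\lambda$. So the good sides carry at least $\ell_n/4\lambda$ vertices, counted separately on each side.

By Lemma~\ref{lem:polygon}, at most $C\ell_n/T$ of these vertices are isolated. Suppose a vertex $y$ of a good side is within $26\delta$ of another side, not the closing one. Then $y$ is within bounded distance of $\tau u$ and $\tau u'$, where $u$ lies on its own piece and $u'$ on a different piece. By properness $d(u,u')$ is bounded. Since $a_n$ is a geodesic, $u$ is within bounded distance of an end of its piece, and so $y$ is within bounded distance of an end of its side. Hence there are at most $C\ell_n/T$ vertices of this kind too.

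Now fix $T$ so large that, for all large $n$, at least $\ell_n/8\lambda$ vertices of good sides remain. Each lies within $26\delta$ of a vertex of the closing side. By properness again, the vertices near a given vertex of the closing side come from a subsegment of $a_n$ of bounded length, so there are at most $C$ of them. Therefore $C(k_n+1)\geq\ell_n/8\lambda$. This contradicts $k_n/\ell_n\to0$, so (1) implies (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:groups}}

The proof of (1) follows the idea of Thurston's covering theorem~\cite{Ca}: short generating sets must repeat.

Let $X$ be a Cayley graph of $G$, with $x_0=1$. If $x\in G$ lies on the axis of a simple element, then by Theorem~\ref{thm:diam}(2) the subgroup $x^{-1}Hx$ is generated by a subset of the $D$--ball about $1$. Only finitely many subgroups arise in this way. Hence all such $x$ lie in finitely many cosets $N_G(H)x_j$ of the normalizer. If $H$ is simply geometrically infinite, it follows that $N_G(H)/H$ is infinite.

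The centralizer of the nonelementary subgroup $H$ is finite, so $N_G(H)/H\to\mathrm{Out}(H)$ has finite kernel. Since $\mathrm{Out}(H)$ is the extended mapping class group, which is virtually torsion-free, some $t\in N_G(H)$ induces an orientation-preserving class of infinite order. If this class were reducible, we would have $t^mct^{-m}=hch^{-1}$ for some $m\neq0$ and $c,h\in H$ with $c\neq1$. Then $c$ and $h^{-1}t^m$ would generate $\Z^2$ in $G$, which is impossible. So $t$ induces a pseudo-Anosov class.

Conversely, given such a $t$ and a simple $\sigma$, the element $t^n\sigma t^{-n}$ is simple and has axis $t^n\sigma^*$. This axis lies uniformly close to $t^nH=Ht^n$. These cosets are distinct, so their distance from $H$ tends to infinity, and $H$ is simply degenerate. Simply degenerate implies simply geometrically infinite by definition. This proves (1).

For (2), let $Y$ be a Cayley graph of $\Gamma$, made into a coarse $PD(3)$ space as in Section~\ref{basic}. Then $H$ acts freely on $Y$ through $\psi$, and $\Phi=\psi$ is equivariant and Lipschitz. If $H$ is not quasiconvex, Theorem~\ref{thm:main} shows that $H_0$ is simply degenerate, and (1) provides $t$.

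The group $G'=\langle H_0,t\rangle=H_0\rtimes\Z$ is the fundamental group of the mapping torus, and is torsion-free. Its normal subgroup $G'\cap\ker\psi$ meets $H_0$ trivially, so it centralizes $H_0$. It is therefore finite, and hence trivial. Finally, Shapiro's lemma and duality give
\[
0\neq H_3(G';\F)\cong H_3(\Gamma;\F[\Gamma/\psi G'])\cong H^0(\Gamma;\F[\Gamma/\psi G']).
\]
A permutation module with a transitive basis has a nonzero invariant vector only if the basis is finite. So $\psi G'$ has finite index. \qed

\subsection{Two examples}\label{examples}

The first example shows that $Y$ cannot be omitted. The amalgam is of the kind used by I.~Kapovich~\cite{Ka} and Matsuda and Oguni~\cite{MO}.

Let $g\geq3$, and let $W<H$ be the fundamental group of the complement of a one-holed torus in $S$. It is free of rank at least $4$, malnormal and quasiconvex. Choose an atoroidal automorphism of $W$, so that $A=W\rtimes\langle t\rangle$ is hyperbolic~\cite{Br}, and put $G=H*_WA$. Then $H$ is hyperbolic relative to $W$~\cite[Theorem 7.11]{Bw4}, so $G$ is hyperbolic relative to $A$~\cite[Theorem 0.1]{Da}. As $A$ is hyperbolic, so is $G$~\cite[Corollary 2.41]{Os}.

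For $1\neq c\in W$, the element $t^nct^{-n}\in H$ has an axis passing uniformly close to $t^n$. The cosets $Ht^n$ are distinct, so $H$ is geometrically infinite. On the other hand, a finite-index subgroup of $H$ is not free, so it fixes exactly one vertex of the Bass--Serre tree, and its normalizer lies in $H$. By Theorem~\ref{thm:groups}(1), no finite-index subgroup of $H$ is simply geometrically infinite.

The second example shows that $H_0$ is needed; compare the use of twisted $I$--bundles in~\cite{MW}. Let $G$ be the fundamental group of a closed hyperbolic 3--manifold that is a union of two twisted $I$--bundles over orientable surfaces, and let $H$ be the group of one core surface. Its index-two subgroup $H_0$ is normal in $G$ with infinite dihedral quotient, so $H$ is geometrically infinite. But $H/H_0$ is a reflection subgroup of this quotient, so $H$ is its own normalizer. By Theorem~\ref{thm:groups}(1), $H$ is not simply geometrically infinite.

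\end{document}
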